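\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\mmu}[1]{\boldsymbol{\mu}_{#1}}
\newcommand{\oD}{{^1\!D_4}}
\newcommand{\iiiD}{{^3\!D_4}}
\newcommand{\viD}{{^6\!D_4}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{mainthm}[equation]{Main Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{parlem}[equation]{Parity Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

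\begin{document}

\title[Classifying varieties and the Rost kernel]
{Stable rationality of classifying varieties in types $B_3$ and $D_4$, and the Rost kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected group of type $B_3$, $\oD$, $\iiiD$, or $\viD$ over a field of characteristic $0$. We determine exactly when its classifying variety $BG$ is stably rational. The answer involves a second obstruction besides the degree $3$ unramified cohomology computed by Merkurjev and Garibaldi.

The proof also shows that Suslin's conjectural description of the kernel of the Rost invariant of $SL_1(A)$ fails, over some extension field, for every central simple algebra $A$ of index divisible by $8$.
\end{abstract}

\maketitle

Let $G$ be a closed subgroup of $SL_n$ over a field $F$ of characteristic $0$, and let $BG := SL_n/G$ be its \emph{classifying variety}. The stable birational class of $BG$ depends only on $G$. There are implications
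\[
\text{stably rational} \ \Rightarrow\ \text{retract rational} \ \Rightarrow\ \text{universally $\CH_0$-trivial},
\]
and the last condition forces all unramified cohomology to be constant. Merkurjev \cite{M:ur} and Garibaldi \cite{G:ur} computed the unramified cohomology of $BG$ in degree $3$ for $G$ simply connected. They found nonconstant classes for certain groups, among them groups of type $\oD$ and $\iiiD$.

That computation does not decide whether $BG$ is stably rational when the obstruction vanishes. We answer this question for every group in four families.

\begin{mainthm}\label{MT}
Let $G$ be a simply connected group of type $B_3$, $\oD$, $\iiiD$, or $\viD$ over $F$. Then $BG$ is stably rational if and only if the corresponding condition below holds.
\[
\begin{array}{c|l}
\text{type} & \text{condition on the Tits algebras}\\ \hline
B_3 & \text{the index is at most $4$}\\
\oD & \text{one of the three is split, and the others have index at most $4$}\\
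\iiiD,\ \viD & \text{all are split}
\end{array}
\]
When the condition fails, $BG$ is not universally $\CH_0$-trivial, and so is not retract rational.
\end{mainthm}

In type $B_3$ the degree $3$ obstruction vanishes over every extension of $F$ \cite{M:ur}. The obstruction that replaces it is the following. For a central simple algebra $A$ over a field $K$, the \emph{Rost kernel} is
\[
R(A) := \{ t \in K^* \mid (t)\cup[A] = 0 \text{ in } H^3(K,\Q/\Z(2)) \}.
\]
It contains the subgroup $S(A)$ generated by the $i$-th powers of reduced norms from $A^{\otimes i}$, for all $i \ge 1$. Suslin conjectured that $R(A) = S(A)$ \cite{Su}. This is true for biquaternion algebras \cite{KLST}, but Merkurjev gave a counterexample in which $A$ is a particular product of three quaternion algebras \cite{M:K}. We show that every algebra of index divisible by $8$ gives one.

\begin{thm}\label{RK}
Let $A$ be a central simple $F$-algebra whose index is divisible by $8$. Then $R(A_K) \ne S(A_K)$ for some finitely generated extension $K/F$.
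\end{thm}

This is an analogue of Suslin's conjecture on the generic element of $SK_1(A)$. That conjecture was proved for index divisible by $4$ in \cite{M:SK}; for the general case see \cite{SK}.

The irrational varieties of type $B_3$ can also be told apart from one another.

\begin{cor}\label{torelli}
Let $q$, $q'$ be $7$-dimensional quadratic forms whose even Clifford algebras are division algebras. Then $B\Spin(q)$ and $B\Spin(q')$ are stably birational if and only if $C_0(q) \cong C_0(q')$.
\end{cor}

The main tool is the inclusion $A_7 \subset E_7$. It shows that $B\Spin(q)$ is stably birational to the quotient of the \emph{split} flag variety of type $E_7$ by an involution. The class of this double cover lies in the Rost kernel of $D = C_0(q)$; see \S\ref{E7.sec}.

The central step is to show that this class is not in $S(D)$ when $D$ is an arbitrary division algebra of this kind. Counterexamples like Merkurjev's use a valuation on $D$, and a given $D$ need not have a suitable one. We prove in \ref{parity} that the question depends only on the parity of certain intersection numbers, and that these numbers are the same for all $D$. One example (\S\ref{eg.sec}) therefore settles every case.

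\begin{rmk}
As in \cite{M:ur} and \cite{G:ur}, the irrational examples are nonsplit groups. We do not settle the rationality problem for split simply connected groups such as $E_8$ and $\Spin_n$ with $n \ge 15$; see \cite{RS} for $n \le 14$. Nor do we treat type ${^2\!D_4}$, or the analogue of \ref{RK} at odd primes.
\end{rmk}

\section{Vocabulary}\label{vocab}

All fields have characteristic $0$. We write $X \approx Y$ when $X$ and $Y$ are stably birational. Our reference for algebraic groups and Tits algebras is \cite{KMRT}.

A simply connected group of type $B_3$ is $\Spin(q)$ with $\dim q = 7$. Its Tits algebra $C_0(q)$ is a product of three quaternion algebras. A group of type $\oD$ has three Tits algebras, one for each fundamental representation of dimension $8$. If one of them is split, then by triality the group is $\Spin(q)$ for an $8$-dimensional form $q$ of trivial discriminant \cite[\S42]{KMRT}.

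\begin{para}\label{models}
\textbf{Models of $BG$.} Suppose that $G \subset U$, where $U$ is the group of units of a semisimple $F$-algebra. Then $BG \approx U/G$, as one sees from the two projections of $(U \times SL_n)/G$.

Twisting $G$ by a cocycle with values in $G$ does not change $BG$, because $H^1(F, SL_n)$ is trivial. So for $G$ simply connected, the stable birational class of $BG$ depends only on the quasi-split inner form and the Tits class.
\end{para}

\begin{para}\label{CH0}
\textbf{Zero-cycles.} We call $X$ \emph{universally $\CH_0$-trivial} if, for a smooth projective model $X'$, the degree map $\CH_0(X'_K) \to \Z$ is bijective for all $K/F$. This property is stably birational and is preserved by field extension. Retract rational varieties have it \cite[\S1]{CTP}.

If $X$ has this property and $\mathsf{M}$ is a cycle module over $F$, then every element of $\mathsf{M}(F(X))$ that is unramified over $F$ comes from $\mathsf{M}(F)$ \cite[2.11]{M:cyc}. This applies in particular to Galois cohomology.
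\end{para}

\begin{para}\label{rost}
\textbf{The Rost invariant.} Let $D$ be a central simple $K$-algebra of exponent at most $2$, so that $S(D) = \Nrd(D^*)\,K^{*2}$. We use two facts.
\begin{enumerate}
\item The Rost invariant of $SL_1(D)$ sends $t \in K^*/\Nrd(D^*) = H^1(K, SL_1(D))$ to $(t) \cup [D]$ \cite[\S11]{MG}.
\item The Rost invariant of the split simply connected group of type $E_7$ has trivial kernel \cite{G:ker}.
\end{enumerate}
\end{para}

\section{$A_7 \subset E_7$}\label{E7.sec}

Let $E$ be the split simply connected group of type $E_7$ over $\Q$, and let $\B$ be its variety of Borel subgroups. The extended Dynkin diagram gives a subgroup $H = SL_8/\mmu2$ of maximal rank, and $SL_8 \to E$ has Rost multiplier $1$. The centers are $Z(E) = \mmu2 \subset Z(H) = \mmu4$. Conjugation by a generator of $Z(H)$ is an involution $\theta$ of $E$, defined over $\Q$, with fixed subgroup $H$.

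The fixed subgroup of an involution has finitely many orbits on $\B$ \cite{Sp}, so $H$ has an open orbit $\Xt$. Since $\B$ is rational, we may choose a Borel subgroup $B \in \Xt(\Q)$. Its stabilizer $M := H \cap B$ is finite, because $\dim H = 63 = \dim \B$.

\begin{lem}\label{M}
The group $M$ is the $2$-torsion subgroup of a split maximal torus of $E$. Its image $\Sigma$ in $PGL_8$ is isomorphic to $\mmu2^6$. There is a decomposition of $M_8(\Q)$ into three quaternion algebras whose standard generators map to a basis of $\Sigma$.
\end{lem}

\begin{proof}
The group $T := B \cap \theta(B)$ is connected and contains a maximal torus. The involution $\theta$ fixes no nonzero vector of its Lie algebra, so it acts there as $-1$, and that Lie algebra is abelian. Hence $T$ is a maximal torus on which $\theta$ acts by inversion. It is split because it lies in $B$. Thus $M = T^\theta \cong \mmu2^7$. It meets $Z(H)$ in $Z(E)$, so $\Sigma = M/Z(E) \cong \mmu2^6$.

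No root is trivial on $M$, since every root pairs to $1$ with some coroot. So the vectors in $\mathrm{Lie}(E)$ fixed by $M$ are those of $\mathrm{Lie}(T)$, which meets $\mathrm{Lie}(H) = \mathfrak{sl}_8$ in $0$. Hence $\Sigma$ fixes only the scalars in $M_8(\Q)$.

Lifts to $GL_8(\Q)$ of elements of $\Sigma$ have scalar squares and commute up to sign. By the previous paragraph, the commutator pairing on $\Sigma$ is nondegenerate. Lifts of a symplectic basis are the required generators.
\end{proof}

Put $X := PGL_8/\Sigma$. The natural map $\pi \colon \Xt = H/M \to X$ is a torsor under $Z(H)/Z(E) = \mmu2$.

\begin{para}\label{twist}
\textbf{Twisting.} Let $D$ be a product of three quaternion algebras over $F$, with a choice of six standard generators. The group $M$ acts on the six generators in \ref{M} through independent sign characters. Twisting by a class $\xi \in H^1(F,M)$ therefore multiplies their squares by six scalars, which we may prescribe. Choose $\xi$ so that the twist of $M_8(F)$ is $D$ with its given generators. Then
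\[
H_\xi = SL_1(D)/\mmu2, \qquad X_\xi = PGL_1(D)/\Sigma,
\]
where $\Sigma$ is now generated by the standard generators of $D$.

Since $M$ lies in a split torus, $\xi$ becomes trivial in $E$. Thus \emph{$E_\xi$ is split and $\B_\xi \cong \B_F$}. In particular, $\Xt_\xi$ is $F$-rational. From now on we write $X_D$, $\Xt_D$, $\B_D$, and so on for the twists by $\xi$.
\end{para}

For an extension $K/F$ and $x \in X_D(K)$, let
\[
\delta(x) \in H^1(K,\mmu2) = K^*/K^{*2}
\]
be the class of the fiber $\pi^{-1}(x)$. For $t \in K^*$, let $\Xt_D^t$ be the twist of $\Xt_D$ by $(t) \in H^1(K,\mmu2)$. Its $K$-points map onto the set of $x$ with $\delta(x) = t$.

\begin{prop}\label{delta}
Let $K$ be an extension of $F$.
\begin{enumerate}
\item We have $\delta(gx) = \Nrd(g)\,\delta(x)$ for $g \in D_K^*$ and $x \in X_D(K)$.
\item If $t \in R(D_K)$, then $\Xt_D^t$ is $K$-rational. Otherwise it has no $K$-point. Hence the image of $\delta$ is $R(D_K)/K^{*2}$.
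\item If $D_K$ is a division algebra, then every $K$-point of $\B_D$ lies in $\Xt_D$.
\end{enumerate}
\end{prop}

\begin{proof}
The center $\mmu8$ of $SL_1(D)$ acts on the fibers of $\pi$ through the fourth power map $\mmu8 \to \mmu2$.

(1) Choose $\lambda \in \overline{K}$ with $\lambda^8 = \Nrd(g)$. The element $g/\lambda$ of $SL_1(D)(\overline K)$ carries $\pi^{-1}(x)$ to $\pi^{-1}(gx)$. It changes the Galois action by the cocycle $\sigma \mapsto \lambda^4/\sigma(\lambda^4)$, whose class is $\Nrd(g)$.

(2) Let $\zeta \in H^1(K,E_\xi)$ be the image of $(t) \in H^1(K,\mmu8)$ under $\mmu8 \to SL_1(D) \to E_\xi$. Then $\Xt_D^t$ is a dense open subset of the twist of $\B_D$ by $\zeta$. If $\zeta$ is trivial, this twist is a split flag variety, so it is rational. Conversely, if the twist has a $K$-point, then $\zeta$ comes from a Borel subgroup of the split group $E_\xi$, so it is trivial. By \ref{rost}, $\zeta$ is trivial if and only if $(t) \cup [D] = 0$.

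(3) A $K$-point of $\B_D$ is a Borel subgroup $B'$ of the split group $E_\xi$. A subgroup of $B'$ of positive dimension contains $\mathbb{G}_a$ or $\Gm$. The anisotropic group $H_\xi$ contains neither. So $H_\xi \cap B'$ is finite, and the orbit of $B'$ is the open one.
\end{proof}

\begin{lem}\label{spin}
Let $q$ be a $7$-dimensional form and $D = C_0(q)$. For suitable standard generators of $D$, we have $B\Spin(q) \approx X_D$.
\end{lem}

\begin{proof}
Fix an orthogonal basis for $q$, and choose the standard generators of $D$ among the even monomials in this basis. Then $\Sigma \subset SO(q) \subset PGL_1(D)$, and $\Sigma$ is the diagonal subgroup of $SO(q)$.

By \ref{models}, $B\Spin(q) \approx GL_1(D)/\Spin(q)$, which is a $\Gm$-torsor over the variety $PGL_1(D)/SO(q)$. The generic fiber of $X_D \to PGL_1(D)/SO(q)$ is the twist of $SO(q)/\Sigma$ by an $SO(q)$-torsor. That is, it is the variety of ordered decompositions of a quadratic space into seven orthogonal lines. By the Gram--Schmidt process, this variety is open in the variety of complete flags of a vector space. So it is rational.
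\end{proof}

\section{A construction}\label{eg.sec}

We need one algebra with $R \ne S$. Its existence is due to Merkurjev \cite{M:K}. The underlying fact about norms from triquadratic extensions goes back to Shapiro, Tignol, and Wadsworth \cite{STW}, and was used in a similar way by Gille \cite{Gi}. We include a short proof.

\begin{prop}\label{example}
Over some field of characteristic $0$ there is a division algebra $D'$, a product of three quaternion algebras, with $R(D') \ne S(D')$.
\end{prop}

Let $(a_1,a_2,a_3) = (2,3,5)$ and $P = \Q(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$. Its Galois group $\Gamma$ is generated by $\sigma_1,\sigma_2,\sigma_3$, where $\sigma_i$ changes the sign of $\sqrt{a_i}$ only. Let $C$ be the $\Q$-torus of triples $(z_1,z_2,z_3)$, with $z_i \in \Q(\sqrt{a_i})^*$, whose three norms are equal. Put $L = \Q(C)$, and let $c \in L^*$ be the common norm.

\begin{lem}\label{torus}
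The element $c$ is not in $L^{*2}\, N_{LP/L}((LP)^*)$.
\end{lem}

\begin{proof}
The character lattice $\Lambda$ of $C$ has basis $z_1,z_2,z_3,c$. In additive notation, $\sigma_i$ sends $z_i$ to $c - z_i$ and fixes the other basis vectors. So $(1+\rho)(1+\tau)$ kills $\Lambda/2$ for all $\rho,\tau \in \Gamma$.

Put $V = (LP)^*/P^*(LP)^{*2}$. Since $C_P$ is a split torus, there is an exact sequence of $\Gamma$-modules
\[
0 \to \Lambda/2 \to V \to \Div(C_P)/2 \to 0 .
\]
Let $\nu$ be the sum of the elements of $\Gamma$. It suffices to show that $\nu V$ meets $\Lambda/2$ in $0$.

Choose one prime divisor in each $\Gamma$-orbit, and an equation $f$ for it. Since $\nu$ kills $\Lambda/2$, the elements $\nu f$ span $\nu V$. If the divisor of $f$ is fixed by some $\sigma \ne 1$, then $(1+\sigma)f \in \Lambda/2$. Completing $\sigma$ to a basis $\rho,\tau,\sigma$ of $\Gamma$ gives
\[
\nu f = (1+\rho)(1+\tau)(1+\sigma)f = 0 .
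\]
The remaining elements $\nu f$ have linearly independent images in $\Div(C_P)/2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of \ref{example}]
Let $D' = (a_1,t_1)\otimes(a_2,t_2)\otimes(a_3,t_3)$ over $L(t_1,t_2,t_3)$. Since $c$ is a norm from each $L(\sqrt{a_i})$, it lies in $R(D')$.

Every element of $D'$ is a central multiple of a skew polynomial
\[
g = \sum_m u_m\, j_1^{m_1} j_2^{m_2} j_3^{m_3}, \qquad u_m \in LP,
\]
where $j_i^2 = t_i$ and $j_i$ acts on $LP$ as $\sigma_i$. We can split $D'$ by sending $u \in LP$ to the diagonal matrix of its conjugates, and $j_i$ to $\sqrt{t_i}$ times the permutation matrix of $\sigma_i$ acting on $\Gamma$. These permutation matrices have determinant $1$.

Order monomials lexicographically. If $g \ne 0$ has leading coefficient $u$, then the polynomial $\Nrd(g)$ has leading coefficient $N_{LP/L}(u)$. Hence $D'$ is a division algebra, and the leading coefficient of every element of $S(D')$ lies in $L^{*2} N_{LP/L}((LP)^*)$. By \ref{torus}, $c \notin S(D')$.
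\end{proof}

\section{The case where $D$ is a division algebra}\label{div.sec}

Keep the notation of \ref{twist}. Let $\eta$ be the generic point of $X_D$. By \ref{delta}(2), $\delta(\eta)$ lies in $R(D_{F(X_D)})$.

\begin{thm}\label{generic}
If $D$ is a division algebra, then $\delta(\eta) \notin S(D_{F(X_D)})$.
\end{thm}

\begin{para}\label{numbers}
\textbf{Intersection numbers.} We first work over $\Q$. Put
\[
Y^\circ := PGL_8 \times \Xt \ \subset\ Y := \PP(M_8) \times \B,
\]
and define $m \colon Y^\circ \to X$ by $m(g,y) = g\,\pi(y)$. This map is $H$-equivariant, where $H$ acts on the first factor by conjugation. Fix an $H$-equivariant projective compactification $\overline X$ of $X$. Let $W \subset Y \times \overline X$ be the closure of the graph of $m$, with projections
\[
Y \xleftarrow{\ p\ } W \xrightarrow{\ \overline m\ } \overline X .
\]
Then $p$ maps $W^\circ := p^{-1}(Y^\circ)$ isomorphically onto $Y^\circ$. The variety $Y$ is smooth of dimension $126$, and $\dim \overline X = 63$. So we may define a homomorphism $d \colon \CH^{63}(Y) \to \Z$ by
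\[
\overline m_* \bigl( p^*\gamma \cap [W] \bigr) = d(\gamma)\, [\overline X].
\]

Twisting by $\xi$ gives in the same way a map $d_D \colon \CH^{63}(Y_D) \to \Z$. Now $Y_D = \PP(D) \times \B_D$ is the product of a projective space and a split flag variety. It is cellular, so its Chow groups do not change under field extension. The same is true of $Y$. Over $\overline F$, the twisted and untwisted diagrams are isomorphic. Therefore
\begin{equation}\label{same}
d_D \text{ and } d \text{ have the same image in } \Z .
\end{equation}
\end{para}

\begin{parlem}\label{parity}
Suppose that $D$ is a division algebra. Then $\delta(\eta)$ lies in $S(D_{F(X_D)})$ if and only if $d$ takes an odd value.
\end{parlem}

\begin{proof}
Write $K = F(X_D)$. It is contained in $F(\Xt_D)$, which is purely transcendental over $F$. So $D_K$ is a division algebra.

Let $Z \subset W_D$ be a $63$-dimensional integral closed subvariety disjoint from $W_D^\circ$. We claim that its degree over $\overline X_D$ is even. We may assume that $Z$ dominates $\overline X_D$. Its generic point gives an $F(Z)$-point of $Y_D$ outside $Y_D^\circ$. Thus either $D_{F(Z)}$ has a nonzero noninvertible element, or $\B_D$ has an $F(Z)$-point outside $\Xt_D$. In both cases $D_{F(Z)}$ is not a division algebra, by \ref{delta}(3) in the second. So $[F(Z):K]$ is even, as claimed.

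Suppose that $\delta(\eta) \in S(D_K)$. By \ref{delta}(1), there is $g \in D_K^*$ with $\delta(g^{-1}\eta) = 1$. Thus $\eta = g\,\pi(y)$ for some $y \in \Xt_D(K)$, and $(g,y)$ is a rational section of $m$. Let $Z_0 \subset W_D$ be the closure of its image. It has degree $1$ over $\overline X_D$. Put $\gamma = p_*[Z_0]$. The classes $p^*\gamma \cap [W_D]$ and $[Z_0]$ agree on $W_D^\circ$, so they differ by a cycle supported outside $W_D^\circ$. By the claim, $d_D(\gamma)$ is odd. By \eqref{same}, $d$ takes an odd value.

Conversely, suppose that $d$, and hence $d_D$, takes an odd value. Then some $63$-dimensional subvariety $Z \subset W_D$ has odd degree over $\overline X_D$. By the claim, it meets $W_D^\circ$. So $\eta = g\,\pi(y)$ over $F(Z)$, and $\delta(\eta)$ lies in $S(D_{F(Z)})$. The norm from $F(Z)$ to $K$ sends reduced norms to reduced norms and squares to squares. Since the degree is odd, $\delta(\eta) \in S(D_K)$.
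\end{proof}

\begin{proof}[Proof of \ref{generic}]
Suppose that $\delta(\eta) \in S(D_{F(X_D)})$. Then $d$ takes an odd value. This condition mentions neither $D$ nor $F$, so we may apply the Parity Lemma to the algebra $D'$ of \ref{example}. As in the proof of the lemma, the map $m$ for $D'$ has a section over some dense open subset $U$ of $X_{D'}$.

Let $t \in R(D')$. By \ref{delta}(2), $t = \delta(x)$ for a rational point $x$ of $X_{D'}$. This variety is homogeneous under $PGL_1(D')$, whose rational points are dense. So $hx \in U$ for some $h \in D'^*$. The section gives rational points $g$ and $y$ with $hx = g\,\pi(y)$. By \ref{delta}(1), $t \in S(D')$. Thus $R(D') = S(D')$, contradicting \ref{example}.
\end{proof}

\begin{cor}\label{notCH0}
If $D$ is a division algebra, then $X_D$ is not universally $\CH_0$-trivial.
\end{cor}

\begin{proof}
For $K/F$, let $\mathsf M_*(K)$ be the quotient of Milnor $K$-theory mod $2$ by the norms from all finite extensions of $K$ that split $D$. This is a cycle module. Indeed, it is the cokernel of the norm map from the cycle module of zero-cycles, with coefficients in Milnor $K$-theory, on the Severi--Brauer variety of $D$ \cite[\S7]{Ro}. We have $\mathsf M_1(K) = K^*/S(D_K)$. The group $\mathsf M_0(K)$ is $0$ if $D_K$ is split, and $\Z/2$ otherwise.

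Let $f \in F(X_D)^*$ represent $\delta(\eta)$, and let $v$ be a discrete valuation of $F(X_D)$ over $F$. Taking the residue of $(f) \cup [D] = 0$ shows that $v(f)$ is even or the residue field splits $D$. So the class of $f$ in $\mathsf M_1(F(X_D))$ is unramified.

If $X_D$ were universally $\CH_0$-trivial, \ref{CH0} would give $f = a \Nrd(g) z^2$, with $a \in F^*$ and with $g$, $z$ defined over $F(X_D)$. Evaluate this identity at $\pi(y)$ for a general point $y \in \Xt_D(F)$. There $f$ takes a square value, so $a \in S(D)$. Then $f \in S(D_{F(X_D)})$, contradicting \ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RK}]
Let $F'$ be obtained from $F$ by adjoining six indeterminates, and let $D$ be the product of the three quaternion algebras that they define. Let $F''$ be the function field of the Severi--Brauer variety of $A_{F'} \otimes D$. By the index reduction formula \cite{SV},
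\[
\ind D_{F''} = \gcd\nolimits_i\ \ind\bigl(A_{F'}^{\otimes i} \otimes D^{\otimes (i+1)}\bigr).
\]
For $i$ odd, the term is $\ind A^{\otimes i}$, which has the same $2$-part as $\ind A$. For $i$ even, it is $8 \ind A^{\otimes i}$, because $D$ is generic. All the terms are divisible by $8$.

So $D_{F''}$ is a division algebra, and it is Brauer equivalent to $A_{F''}$. The groups $R$ and $S$ depend only on the Brauer class. Now apply \ref{generic} to $D_{F''}$.
\end{proof}

\section{The case where $D$ has index at most $4$}

\begin{prop}\label{ind4}
If $\ind D \le 4$, then $X_D$ is stably rational.
\end{prop}

\begin{proof}
By Albert's theorem, $D$ is Brauer equivalent to a biquaternion algebra $D_0$. Hence $R(D_K) = \Nrd(D_{0,K}^*)\,K^{*2}$ for every extension $K/F$ \cite{KLST}.

Consider the two maps
\begin{align*}
U_1 &:= (\Xt_D \times \Gm)/\mmu2 \to \Gm, & (y,\lambda) &\mapsto \lambda^2,\\
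U_2 &:= GL_1(D_0) \times \Gm \to \Gm, & (g,z) &\mapsto \Nrd(g)\,z^{-2},
\end{align*}
and let $U$ be their fiber product. The variety $U_1$ is a $\Gm$-torsor over $X_D$, and its fiber over $t \in \Gm$ is $\Xt_D^t$. Let $J$ be the kernel of the second map. It is an extension of $SL_1(D_0)/\mmu2$ by the subgroup $\{(\lambda,\lambda^2)\} \cong \Gm$. Since $SL_1(D_0)/\mmu2$ is the special orthogonal group of an Albert form of $D_0$, the group $J$ is rational.

The generic point of $U_2$ maps to an element of $R(D_{F(U_2)})$. By \ref{delta}(2), the generic fiber of $U \to U_2$ is rational. So $U$ is rational.

By \ref{delta}(2) again, the generic point of $U_1$ maps to an element of $R(D_{F(U_1)})$. That element has the form $\Nrd(g) z^{-2}$, so the $J$-torsor $U \to U_1$ is generically trivial. Thus $U$ is birational to $U_1 \times J$, and $X_D \approx U_1 \approx U$.
\end{proof}

\section{The case where $G$ has trivial Tits algebras}

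\begin{prop}\label{triv}
If $G$ is simply connected of type $D_4$ and all its Tits algebras are split, then $BG$ is stably rational.
\end{prop}

The proof uses the familiar generic stabilizer of a twisted composition; compare \cite[\S36]{KMRT}. We begin with that stabilizer.

\begin{lem}\label{A2}
If $G'$ is simply connected of type $A_2$, then $BG'$ is stably rational.
\end{lem}

\begin{proof}
Write $G' = SU(A,\tau)$, where $A$ has degree $3$ over a quadratic \'etale algebra $Z$. By \ref{models}, $BG'$ is stably birational to the variety of pairs $(s,z)$ with $s \in A^*$ symmetric, $z \in Z^*$, and $\Nrd(s) = N(z)$. Multiplying $(s,z)$ by a scalar $\lambda$ multiplies $\Nrd(s)/N(z)$ by $\lambda$. So this variety is an open subset of a projective space.
\end{proof}

\begin{proof}[Proof of \ref{triv}]
Let $\mathfrak C$ be the split Cayley algebra, with norm $n$ and trace $\tr$. The group $\Spin_8 \rtimes S_3$ acts on $\mathfrak C^3$, the off-diagonal part of the split Albert algebra. Even permutations permute the three entries, and odd permutations also conjugate them; see \cite[\S3]{G:ur}. The map
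\[
\varphi(c_0,c_1,c_2) := \bigl(n(c_0),\, n(c_1),\, n(c_2);\ \tr(c_0c_1c_2)\bigr)
\]
is $\Spin_8$-invariant and $S_3$-equivariant.

Over an algebraic closure, $\Spin_8$ is transitive on pairs $(c_0,c_1)$ with given nonzero norms, with stabilizer $G_2$. In turn, $G_2$ is transitive on octonions with given general norm and trace, with stabilizer $SL_3$. So a general geometric fiber of $\varphi$ is $\Spin_8/SL_3$.

Let $L$ be the cubic \'etale algebra attached to $G$, with discriminant $\Delta$ and homomorphisms $\iota_0,\iota_1,\iota_2 \colon L \to \overline F$. By \ref{models}, we may assume that $G$ is the twist of $\Spin_8$ by the $S_3$-torsor of $L$. Twisting $\varphi$ gives a $G$-invariant map $\varphi \colon V \to L \oplus F$ from a representation $V$ of $G$.

We claim that this map is surjective on $K$-points for all $K/F$. In Zorn's model of $\mathfrak C$ there are trace zero elements $u_1,u_2,u_3,v$ with the following two properties. First, $n(\sum x_k u_k + yv) = \pm x_1y$. Second, on their span the trilinear form $\tr(c_0c_1c_2)$ is, up to sign, the determinant of the $x$-coordinates. For $x_1,x_2,x_3,y \in L \otimes K$, the triple
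\[
c_i = \sqrt{\Delta}\,\Bigl(\sum\nolimits_k \iota_i(x_k)u_k + \iota_i(y)v\Bigr) \qquad (i = 0,1,2)
\]
is a $K$-point of $V$. Its image is
\[
\bigl(\pm\Delta\, x_1y;\ \pm\Delta^{3/2}\det(\iota_i(x_k))\bigr).
\]
Let $1,e_2,e_3$ be a basis of $L$, and take $(x_1,x_2,x_3) = (1,e_2,se_3)$. As $y \in L \otimes K$ and $s \in K$ vary, we obtain every value. This proves the claim.

Now $(SL_n \times V)/G$ is a vector bundle over $BG$, and $\varphi$ maps it to the affine space $L \oplus F$. Let $K$ be the function field of that affine space. The generic fiber is a homogeneous space under $SL_n$ over $K$. By the claim it has a $K$-point, whose stabilizer $G'$ is a form of $SL_3$. So the generic fiber is $BG'$, which is stably rational over $K$ by \ref{A2}.
\end{proof}

\section{Proof of the main theorem}

\begin{para}\label{B3}
\textbf{Type $B_3$.} Here $BG \approx X_D$ by \ref{spin}, where $D$ is the Tits algebra of $G$. Apply \ref{ind4} if $\ind D \le 4$, and \ref{notCH0} if $\ind D = 8$.
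\end{para}

\begin{para}
\textbf{Type $\oD$.} Suppose first that none of the three Tits algebras is split. Then the Rost invariant $r_G$ has order $4$ \cite[15.4]{MG}, and $2r_G$ gives a nonconstant unramified class in $H^3(F(BG),\Q/\Z(2))$ \cite[\S8]{M:ur}. By \ref{CH0}, $BG$ is not universally $\CH_0$-trivial.

Otherwise $G = \Spin(q)$, where $q$ has dimension $8$ and trivial discriminant. After scaling, $q = \langle 1 \rangle \perp q_0$, and the two half-spin Tits algebras are both $C_0(q_0)$. The group $G$ has an open orbit on the projective space $\PP^7$ of $q$, with stabilizer $\Spin(q_0) \times \mmu2$. So the projective bundle $(SL_n \times \PP^7)/G$ over $BG$ contains $B(\Spin(q_0) \times \mmu2)$ as an open subset. Since $B\mmu2$ is stably rational, $BG \approx B\Spin(q_0)$. We conclude by \ref{B3}.
\end{para}

\begin{para}
\textbf{Types $\iiiD$ and $\viD$.} If all the Tits algebras are split, apply \ref{triv}. Suppose that they are not. In type $\iiiD$, the main theorem of \cite{G:ur} gives a nonconstant unramified class of degree $3$. So $BG$ is not universally $\CH_0$-trivial.

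In type $\viD$, let $F'/F$ be the $S_3$-extension over which $G$ becomes inner. The center $Z$ of $G$ is the simple $2$-dimensional $\mathbb{F}_2[S_3]$-module, which is injective. So the inclusion $Z \to R_{F'/F}(Z)$ splits, and $H^2(F,Z) \to H^2(F',Z)$ is injective. Hence the Tits class of $G$ stays nonzero over the quadratic subfield of $F'$, where $G$ has type $\iiiD$. Thus $BG$ is not universally $\CH_0$-trivial over that field, and so not over $F$. This proves the Main Theorem. \qed
\end{para}

\begin{proof}[Proof of Corollary \ref{torelli}]
Put $D = C_0(q)$ and $D' = C_0(q')$. If $D \cong D'$, the two groups have the same Tits class, and \ref{models} applies.

Conversely, suppose that $B\Spin(q) \approx B\Spin(q')$. Let $K$ be the function field of the variety of right ideals of $D$ of reduced dimension $4$. Then $\ind D_K \le 4$, so both classifying varieties are stably rational over $K$. By the Main Theorem, $\ind D'_K \le 4$. The index reduction formula for this variety \cite{Bl} gives
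\[
\ind D'_K = \gcd\bigl(8,\ 4\ind(D \otimes D')\bigr).
\]
So $D \otimes D'$ is split, and $D \cong D'$.
\end{proof}

\end{document}
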